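# The small-friction exponent of Langevin diffusion in a periodic potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D_\gamma$ be the effective diffusion matrix of a Langevin particle with friction $\gamma$ in a smooth periodic potential. For non-separable potentials, simulations have suggested that $D_\gamma\sim\gamma^{-\sigma}$ as $\gamma\to0$, with a non-universal exponent $\sigma<1$. We prove that the exponent is $1$ for every smooth potential in every dimension. In dimension two, $\gamma D_\gamma$ converges to a positive definite matrix. In dimensions three and higher the limit still exists, but it can be arbitrarily small for arbitrarily weak potentials. We also prove a joint diffusive and small-friction invariance principle conjectured by Hairer and Pavliotis.

## 1. Introduction

Let $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$ and $V\in C^\infty(\mathbb T^d)$. Consider
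$$dq_t=p_t\,dt,\qquad dp_t=-\nabla V(q_t)\,dt-\gamma p_t\,dt+\sqrt{2\gamma/\beta}\,dB_t .$$
Its invariant probability on $\mathbb T^d\times\mathbb R^d$ is $\mu=Z^{-1}e^{-\beta H}dq\,dp$, where $H=H_V=|p|^2/2+V(q)$. With $q_t$ lifted to $\mathbb R^d$, the process $\varepsilon q_{t/\varepsilon^2}$ converges as $\varepsilon\to0$ to a Brownian motion with covariance $2D_\gamma$. By Einstein's relation, $\beta D_\gamma$ is the mobility. The problem is to determine how $D_\gamma$ behaves as $\gamma\to0$.

### Previous results

For $d=1$, Hairer and Pavliotis [HP] proved that $\gamma D_\gamma$ has a positive limit. This extends to separable potentials $\sum_iV_i(q_i)$. The upper bound $D_\gamma=O(1/\gamma)$ holds in every dimension.

For non-separable potentials, Pavliotis, Stoltz and Vaes [PSV, §1] record that no theoretical results on this limit exist, and I know of none since. They survey the numerical evidence in $d=2$:

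- Chen, Baldan and Ying [CBY] found $\sigma\approx1/2$.
- Braun and Ferrando [BF] found $0\le\sigma\le1/3$, and suggested that $\sigma$ might vanish for all non-separable potentials.
- Roussel [R] and [PSV] found exponents that depend on the potential. In [PSV] a universal scaling is not expected.

### New results

Fix $\beta>0$. Proposition 6 below shows that
$$K_0(V):=\lim_{\gamma\to0}\gamma D_\gamma(V)$$
always exists. Let $\mathcal V$ be any bounded subset of $C^\infty(\mathbb T^d)$, for example a single potential. Matrix inequalities are inequalities of quadratic forms.

**Theorem 1 (the exponent is one).** Let $d\ge2$ and $0<\sigma<1$. There is $c>0$ such that, for all $V\in\mathcal V$ and $0<\gamma\le1$,
$$c\,\gamma^{-\sigma}\,\mathrm{Id}\le D_\gamma\le(\beta\gamma)^{-1}\mathrm{Id}.$$
Thus $e\cdot D_\gamma e=\gamma^{-1+o(1)}$ for every unit vector $e$.

**Theorem 2 (dimension two).** Let $d=2$. There is $c>0$ such that, for all $V\in\mathcal V$ and $\gamma>0$,
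$$\gamma D_\gamma\ge K_0(V)\ge c\,\mathrm{Id}.$$
Thus $D_\gamma\sim K_0(V)/\gamma$. Moreover, $K_0(V)\to\beta^{-1}\mathrm{Id}=K_0(0)$ as $V\to0$ in $C^\infty$.

**Theorem 3 (higher dimensions differ).** Let $d\ge3$. There are trigonometric polynomials $V_m\to0$ in $C^\infty$ with $K_0(V_m)\to0$. In particular, Theorem 1 with $\sigma=1$ is true for $d=2$ and false for every $d\ge3$.

**Theorem 4 (joint limit).** Let $d\ge1$, and start the process from $\mu$. As $\gamma\to0$ and $\varepsilon\to0$ at arbitrary relative rates,
$$\varepsilon\gamma\,\big(q_{t/(\gamma\varepsilon^2)}-q_0\big)$$
converges in law in $C([0,\infty);\mathbb R^d)$ to a Brownian motion with covariance $2K_0(V)$.

Hairer and Pavliotis proved Theorem 4 for $d=1$ and $\varepsilon=\gamma^\alpha$ with $\alpha>1/2$. They conjectured it for $0<\alpha<1/2$ [HP, Theorem 1.2 and Remark 1.3].

The lower bounds come from high energies, so their constants contain a Boltzmann factor that can be very small. They are therefore compatible with simulations over a finite range of $\gamma$, but they show that the fitted exponents cannot persist. I do not decide whether $K_0(V)$ can be singular for a single smooth $V$ when $d\ge3$.

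### Method

The starting point is an argument of Gastaldello, Pavliotis, Stoltz and Vaes [GPSV, §5] for the mean-field limit. They use the twisted gradient $\nabla_p-\nabla_q$, motivated by [LO], to bound the gradient of the solution of the kinetic Poisson equation uniformly in the number of particles. They then identify its weak limit using a restricted class of test functions.

We apply this argument with the friction as the singular parameter. The test functions become exact or approximate first integrals of the Hamiltonian flow. Sobolev first integrals play a similar role in convection-enhanced diffusion [BGW, FP], and [HP] test against functions of the energy when $d=1$.

The main new steps are to construct such integrals for non-integrable systems (Sections 3 and 4) and to obstruct them when $d\ge3$ (Section 5).

## 2. Reduction to first integrals

Rescaling momentum and time gives
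$$\gamma D_\gamma(V;\beta)=\beta^{-1}\tilde\gamma D_{\tilde\gamma}(\beta V;1),\qquad\tilde\gamma=\sqrt\beta\,\gamma.$$
We therefore take $\beta=1$ from now on.

Write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\mu)$. The space $H^1=H^1(\mu)$ involves the full gradient $\nabla=(\nabla_q,\nabla_p)$. The measure $\mu$ is comparable to the product of Lebesgue measure on $\mathbb T^d$ and a Gaussian. Hence it satisfies a Poincaré inequality, and $H^1$ embeds compactly in $L^2(\mu)$.

Set
$$A=p\cdot\nabla_q-\nabla V\cdot\nabla_p,\qquad \mathcal L_\gamma=\gamma^{-1}A+\Delta_p-p\cdot\nabla_p .$$
The operator $A$ is antisymmetric and generates the Hamiltonian flow. The operator $\mathcal L_\gamma$ generates $X_t=(q_{t/\gamma},p_{t/\gamma})$.

Let $\mathcal P$ be the space of smooth functions whose derivatives of all orders grow at most polynomially. We use the following standard fact [T, K, LMS]: for mean-zero $g\in\mathcal P$, the equation $-\mathcal L_\gamma u=g$ has a unique mean-zero solution $u\in\mathcal P$.

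For a unit vector $e$, let $\phi_\gamma=\phi_\gamma^e$ be the solution for $g=e\cdot p$. With $K_\gamma=\gamma D_\gamma$, the Green–Kubo formula [HP, PSV] reads
$$e\cdot K_\gamma e=\langle e\cdot p,\phi_\gamma\rangle=\|\nabla_p\phi_\gamma\|^2. \tag{1}$$
The middle term equals $\int e\cdot\nabla_p\phi_\gamma\,d\mu\le\|\nabla_p\phi_\gamma\|$. This gives the known upper bound $K_\gamma\le\mathrm{Id}$.

The next lemma is the estimate of [GPSV, §5.1], with the twisted gradient weighted by $\gamma$. For $d=1$, a uniform $H^1$ bound on $\phi_\gamma$ is already in [HP].

**Lemma 5.** If $0<\gamma\le1$, $u\in\mathcal P$ has mean zero and $g=-\mathcal L_\gamma u$, then $\|u\|_{H^1}\le C\|g\|_{H^1}$. The constant depends only on $d$ and a bound for $\|V\|_{C^2}$.

*Proof.* Let $T=\nabla_p-\nabla_q$. Commuting $T$ with $\mathcal L_\gamma$ gives
$$\gamma Tg=-\gamma\mathcal L_\gamma Tu+Tu-(1-\gamma+\nabla^2V)\nabla_pu .$$
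Take the scalar product with $Tu$. The first term on the right contributes $\gamma\|\nabla_pTu\|^2\ge0$, so
$$\|Tu\|\le(1+\|\nabla^2V\|_\infty)\|\nabla_pu\|+\gamma\|Tg\|.$$
By the Poincaré inequality, $\|\nabla_pu\|^2=\langle g,u\rangle\le C\|g\|\|\nabla u\|$. Hence $\|\nabla u\|^2\le C\|g\|\|\nabla u\|+C\|\nabla g\|^2$, and the claim follows. ∎

In particular, $\phi_\gamma$ is bounded in $H^1$ for $\gamma\le1$. Testing its equation against $f$ gives
$$\langle e\cdot p,f\rangle=\langle\nabla_p\phi_\gamma,\nabla_pf\rangle+\gamma^{-1}\int\phi_\gamma\,Af\,d\mu . \tag{2}$$
This extends from $C_c^\infty$ to all $f\in H^1$, because $\phi_\gamma\in\mathcal P$. Consequently, for $\gamma\le1$,
$$\langle e\cdot p,f\rangle\le(e\cdot K_\gamma e)^{1/2}\|\nabla_pf\|+C\gamma^{-1}\|Af\|. \tag{3}$$

Let $\mathcal F_V=\{f\in H^1:Af=0\}$ be the space of $H^1$ first integrals.

**Proposition 6.** As $\gamma\to0$, the functions $\phi_\gamma$ converge weakly in $H^1$ to some $\phi_0\in\mathcal F_V$. Both $\phi_\gamma$ and $\nabla_p\phi_\gamma$ converge strongly in $L^2(\mu)$. The limit $K_0$ exists, $K_\gamma\ge K_0$ for all $\gamma>0$, and
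$$e\cdot K_0e=\langle e\cdot p,\phi_0\rangle=\max_{f\in\mathcal F_V}\big\{2\langle e\cdot p,f\rangle-\|\nabla_pf\|^2\big\}. \tag{4}$$
The map $V\mapsto e\cdot K_0(V)e$ is upper semicontinuous for the $C^2$ topology.

*Proof.* Let $\phi_0$ be a weak limit point in $H^1$. Multiplying (2) by $\gamma$, with $f\in C_c^\infty$, shows that $A\phi_0=0$. For $f\in\mathcal F_V$, the singular term in (2) vanishes, so
$$\langle e\cdot p,f\rangle=\langle\nabla_p\phi_\gamma,\nabla_pf\rangle=\langle\nabla_p\phi_0,\nabla_pf\rangle. \tag{5}$$
The difference $u$ of two limit points therefore satisfies $\nabla_pu=0$. Then $p\cdot\nabla_qu=Au=0$, so $u$ is constant, and hence zero. Thus the whole family converges weakly in $H^1$ and strongly in $L^2(\mu)$.

By (1) and (5), $e\cdot K_\gamma e\to\langle e\cdot p,\phi_0\rangle=\|\nabla_p\phi_0\|^2$. Taking $f=\phi_0$ in (5) also gives
$$e\cdot K_\gamma e=\|\nabla_p\phi_0\|^2+\|\nabla_p(\phi_\gamma-\phi_0)\|^2 .$$
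This proves the strong convergence of $\nabla_p\phi_\gamma$ and the inequality $K_\gamma\ge K_0$. The expression maximised in (4) equals $\|\nabla_p\phi_0\|^2-\|\nabla_p(f-\phi_0)\|^2$, which proves (4).

Finally, let $V_n\to V$ in $C^2$. The maximisers $\phi_0$ for $V_n$ are bounded in $H^1$ by Lemma 5, and their weak limit points belong to $\mathcal F_V$. The densities of the Gibbs measures of $V_n$ with respect to $\mu$ tend uniformly to $1$. Upper semicontinuity now follows from (4) and weak lower semicontinuity of the norm. ∎

## 3. Approximate first integrals: proof of Theorem 1

Let
$$\mathrm{DC}_\kappa=\{\omega\in\mathbb R^d:|k\cdot\omega|\ge\kappa|k|^{-d}\text{ for all }k\in\mathbb Z^d\setminus\{0\}\}.$$
These sets increase as $\kappa$ decreases, and their union has full measure. We use the following special case of Pöschel's theorem [P, Theorem A]. See also [BCFT] for its formulation as a conjugacy.

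**KAM theorem.** *Fix $d\ge2$, $n\ge2$ and $\kappa,\Lambda>0$. For all $V$ close enough to $0$ in $C^\infty$, there is a $C^n$ embedding*
$$\Theta_V:\mathbb T^d\times\{|\omega|\le\Lambda\}\to\mathbb T^d\times\mathbb R^d$$
*such that $t\mapsto\Theta_V(\theta+t\omega,\omega)$ is an orbit of $H_V$ whenever $\omega\in\mathrm{DC}_\kappa$. Moreover, $\|\Theta_V-\mathrm{id}\|_{C^n}\to0$ as $V\to0$.*

Write $\Omega_V$ for the $\omega$-component of $\Theta_V^{-1}$. The dilation $(q,p)\mapsto(q,Rp)$ maps orbits of $H_{V/R^2}$ to orbits of $H_V$, up to a change of time scale. The theorem therefore applies to every potential at high energy.

*Proof of Theorem 1.* Choose $n$ with
$$n-2-\frac d2\ge\frac{d+2}{1-\sigma}.$$
Choose $\kappa$ and finitely many Lebesgue density points $\omega_j$ of $\mathrm{DC}_\kappa$, with $|\omega_j|<2$, such that every unit vector $e$ satisfies $e\cdot\omega_j\ge1$ for some $j$.

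Take $\Lambda=3$. Fix $R$ so large that $\|\Theta_{V/R^2}-\mathrm{id}\|_{C^n}\le1/4$ for all $V\in\mathcal V$. Use the coordinates $(\theta,\omega)=\Theta_{V/R^2}^{-1}(q,p/R)$, and put $\Omega(q,p)=\Omega_{V/R^2}(q,p/R)$. All constants below are uniform in $V\in\mathcal V$.

Let $G(\theta,\omega)$ be the function $A\Omega$ in these coordinates. It is bounded in $C^{n-1}$ and vanishes for $\omega\in\mathrm{DC}_\kappa$.

For each $\theta$, the Taylor polynomial of degree $n-2$ of $G(\theta,\cdot)$ at $\omega_j$ is zero. Otherwise its lowest nonzero homogeneous term would make $G(\theta,\cdot)$ nonzero on an open truncated cone with vertex $\omega_j$. This is impossible at a density point of $\mathrm{DC}_\kappa$. Hence
$$|A\Omega|\le C|\Omega-\omega_j|^{n-1}.$$

Given $e$, choose $j$ with $e\cdot\omega_j\ge1$. Let $\chi\ge0$ be a nonzero smooth function supported in the unit ball. For $r\le1/4$, set
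$$f=\chi\big((\Omega-\omega_j)/r\big),$$
extended by zero. On its support, $e\cdot p\ge R/2$, and the density of $\mu$ in the coordinates $(\theta,\omega)$ is bounded above and below. Therefore
$$\langle e\cdot p,f\rangle\ge cr^d,\qquad\|\nabla_pf\|\le Cr^{d/2-1},\qquad\|Af\|\le Cr^{n-2+d/2}.$$
Inserting these in (3) and dividing by $r^d$ gives
$$c\le C(e\cdot K_\gamma e)^{1/2}r^{-(d+2)/2}+C\gamma^{-1}r^{n-2-d/2}.$$
Take $r=r_0\gamma^{(1-\sigma)/(d+2)}$. For a small fixed $r_0$, the last term is at most $c/2$ for all $\gamma\le1$. Thus $e\cdot K_\gamma e\ge c'\gamma^{1-\sigma}$. The upper bound was proved after (1). ∎

## 4. Exact first integrals: proof of Theorem 2

With two degrees of freedom, KAM tori separate the energy levels. They also have positive measure. Together these facts give a Lipschitz first integral that varies across the tori and, on each energy level, is constant in every gap.

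**Construction.** Let
$$\mathcal C_\kappa=\{\vartheta\in\mathbb T:(\cos\vartheta,\sin\vartheta)\in\mathrm{DC}_\kappa\}.$$
This set is closed and invariant under $\vartheta\mapsto\vartheta+\pi$. Its complement has measure at most $C\kappa\sum_{k\ne0}|k|^{-3}=O(\kappa)$.

Write $e=(\cos\vartheta_e,\sin\vartheta_e)$. Let $F$ be the mean-zero Lipschitz function on $\mathbb T$ with
$$F'(\vartheta)=-\sin(\vartheta-\vartheta_e)\,\mathbf 1_{\mathcal C_\kappa}(\vartheta).$$
It exists because the symmetry of $\mathcal C_\kappa$ makes the right side integrate to zero. It is constant on each component of $\mathbb T\setminus\mathcal C_\kappa$. Integration by parts gives
$$\int_{\mathbb T}\cos(\vartheta-\vartheta_e)F\,d\vartheta=\int_{\mathcal C_\kappa}\sin^2(\vartheta-\vartheta_e)\,d\vartheta\ge\pi-C\kappa. \tag{6}$$

Let $\chi\in C_c^\infty(0,\infty)$. Choose $\Lambda$ so that the function $\rho\mapsto\chi(\rho^2/2)$ on $(0,\infty)$ is supported in $(1/\Lambda,\Lambda)$. Apply the KAM theorem with $n=2$, radius $\Lambda$ and Diophantine constant $\kappa/\Lambda$.

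For small $V$, the support of $\chi(H_V)$ lies in the region $\{1/\Lambda<|\Omega_V|<\Lambda\}$. Therefore
$$f_V=\chi(H_V)\,F(\arg\Omega_V)$$
is a compactly supported Lipschitz function.

We claim that $f_V\in\mathcal F_V$. Consider an orbit on which $\chi(H_V)\ne0$.

- If $\arg\Omega_V\in\mathcal C_\kappa$ at some time, then $\Omega_V\in\mathrm{DC}_{\kappa/\Lambda}$ at that time. The orbit lies on a KAM torus, so $\Omega_V$ is constant along it.
- Otherwise $\arg\Omega_V$ stays, by continuity, in one component of $\mathbb T\setminus\mathcal C_\kappa$. There $F$ is constant.

In both cases $f_V$ is constant along the orbit, which proves the claim.

As $V\to0$, the functions $f_V$ have uniformly bounded supports and Lipschitz constants. They converge uniformly, also in $e$, to
$$f_0=\chi(|p|^2/2)F(\arg p).$$

**Positivity.** Fix a nonzero $\chi\ge0$, and fix $\kappa$ so that the right side of (6) is positive. In polar coordinates, (6) shows that $\int(e\cdot p)f_0\,dq\,dp$ has a positive lower bound independent of $e$. We can therefore fix $R$ so large that
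$$\int(e\cdot p)f_{V/R^2}\,dq\,dp\ge c>0\qquad\text{for all }V\in\mathcal V,\ |e|=1.$$
The function
$$f(q,p)=\exp(H_V(q,p))\,f_{V/R^2}(q,p/R)$$
belongs to $\mathcal F_V$. It satisfies $\langle e\cdot p,f\rangle\ge Z^{-1}R^3c$ and $\|\nabla_pf\|\le C$. Optimising over multiples of $f$ in (4) gives
$$e\cdot K_0(V)e\ge\frac{\langle e\cdot p,f\rangle^2}{\|\nabla_pf\|^2}\ge c'>0 .$$

**Weak potentials.** Fix $\chi$ and $\kappa$, and let $V\to0$. In the coordinates $(\theta,\omega)$, the factors $F(\arg\omega)$ and $F'(\arg\omega)$ do not depend on $V$. All other factors in the integrals $\langle e\cdot p,f_V\rangle$ and $\|\nabla_pf_V\|^2$ converge uniformly. Hence (4) gives
$$\liminf_{V\to0}e\cdot K_0(V)e\ge2\langle e\cdot p,f_0\rangle-\|\nabla_pf_0\|^2,$$
where the right side is computed with $V=0$.

As $\kappa\to0$, we have $F\to\cos(\cdot-\vartheta_e)$ in $H^1(\mathbb T)$. Next take $\chi(\rho^2/2)$ to be $\rho$, cut off near $0$ and near $\infty$. In this way $f_0$ can be made arbitrarily close to $e\cdot p$ in $H^1$, and the right side tends to $2-1=1$. Since $K_0\le\mathrm{Id}$, the proof is complete. ∎

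## 5. Obstructions in higher dimensions: proof of Theorem 3

We construct potentials for which every $H^1$ first integral depends only on the energy along many resonances. The geometry follows Arnold's mechanism [A], with a perturbation that vanishes near a family of hyperbolic tori. We describe the splitting of their invariant manifolds by a function on a torus, as in [LMSa].

Write $q=(q',q'')\in\mathbb T^2\times\mathbb T^{d-2}$ and $p=(p',p'')$. Fix $v\in\mathbb R^2$ of irrational slope. List as $k_1,k_2,\dots$ the primitive vectors $k\in\mathbb Z^2$ with $k\cdot v>0$.

In Steps 1–4, fix $m\ge2$ and put
$$U(q')=\sum_{j\le m}\cos(k_j\cdot q'),\qquad \mathcal J_m=\Big\{(h,a)\in\mathbb R\times\mathbb R^{d-2}:\frac{|a|^2}2+\frac1m<h<m\Big\}.$$
Choose $\eta>0$ and a small open disc $\mathcal O\subset\mathbb T^2$, centred at a small positive multiple of $v$, on which
$$3\eta<k_j\cdot q'<\pi-3\eta\qquad(j\le m).$$
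The potential will be
$$V_m=\delta^2U(q')+W(q),\qquad W\in C_c^\infty(\mathcal O\times\mathbb T^{d-2}).$$
We choose $\delta$ first and $W$ afterwards.

A *channel* is a pair $(k,\vartheta_0)$ with $k\in\{k_1,\dots,k_m\}$ and $k\perp(\cos\vartheta_0,\sin\vartheta_0)$. There are $2m$ channels.

### Step 1. Invariant graphs

We use the classical averaging theorem in the following form; see [H, Chapters IV–V] and [FS].

**Averaging theorem.** *Consider $dz/dy=\delta P(z,y,E,\delta)$ in the plane, where $P$ is smooth and $2\pi$-periodic in $y$, and $E$ ranges over a compact interval. Suppose the $y$-average of $P(\cdot,y,E,0)$ has a hyperbolic saddle $z_0$. For small $\delta>0$ there is a unique $2\pi$-periodic solution near $z_0$. It is hyperbolic and tends to $z_0$ as $\delta\to0$. It and its invariant manifolds depend smoothly on $E$. Compact arcs of the stable and unstable curves through $z_0$ are $C^1$ limits of the corresponding arcs in the sections $y=\mathrm{const}$, uniformly in $y$ and $E$.*

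Fix a channel. Choose $l\in\mathbb Z^2$ with $\det(k,l)=\pm1$ and $l\cdot(\cos\vartheta_0,\sin\vartheta_0)>0$. Use the coordinates $x=k\cdot q'$ and $y=l\cdot q'$, and lift $x$ to $\mathbb R$.

Consider the planar system with potential $\delta^2U$ at energy $E\in[1/(2m),2m]$, for $\arg p'$ near $\vartheta_0$. Use $y$ as time and define $\xi$ by $dx/dy=\delta\xi$. The equations have the form required above, with
$$\frac{d\xi}{dy}=-\delta\,\frac{(k-\delta\xi\,l)\cdot\nabla U}{\dot y^2}.$$
Here $\dot y$ is determined smoothly by the energy. At $\delta=0$ it is a positive constant depending only on $E$.

The $y$-average of $-k\cdot\nabla U$ is $|k|^2\sin x$. The averaged system is therefore the pendulum
$$x'=\xi,\qquad\xi'=c_E^2\sin x,\qquad c_E>0.$$
The curve $\xi=2c_E\sin(x/2)$ is the unstable curve of $x=0$ over $(-2\pi,2\pi)$. It is the stable curve of $x=2\pi$ over $(0,4\pi)$.

For small $\delta$ we obtain a hyperbolic periodic orbit $\Gamma_E$ near $x=0$. Its unstable manifold contains a smooth graph over $\{|x|\le3\pi/2\}$. The stable manifold of its translate by $2\pi$ contains a smooth graph over $\{|x-2\pi|\le3\pi/2\}$.

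Fix $\delta$ so small that $\|\delta^2U\|_{C^m}\le1/(2m)$ and that the following hold for all channels and all such $E$.

1. The orbit $\Gamma_E$ lies in $\{|x|<\eta\}$. On the unstable graph, $x\dot x>0$ where $|x|\ge\eta$. On the stable graph, $(2\pi-x)\dot x>0$ where $|x-2\pi|\ge\eta$.
2. On the stable graph, $|\arg p'-\vartheta_0|\le1/m$.
3. Every orbit on the unstable graph that goes from $x=\eta$ to $x=\pi$ passes over $\mathcal O$.

Property 3 holds because $x$ changes by $O(\delta)$ during each turn in $y$.

For $I=(h,a)$ in a neighbourhood of $\overline{\mathcal J_m}$, put $E=h-|a|^2/2$. The torus $\mathcal T_I=\Gamma_E\times\{p''=a\}$ is invariant for the full system, since $W$ vanishes near it. Define the following subsets of the lifted configuration space:
$$X^u=\{-2\eta<x<\pi+\eta\},\qquad X^s=\{\pi-\eta<x<2\pi+2\eta\},\qquad\Sigma=\{x=\pi\}\cong\mathbb T^{d-1}.$$

For $W=0$, take the products of the planar graphs with $\{p''=a\}$. This gives an unstable graph $p=\alpha_I^u(q)$ over $X^u$ and a stable graph $p=\alpha^s_I(q)$ over $X^s$. Both are Lagrangian and lie in $\{H=h\}$.

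Every admissible $W$ vanishes on $X^s$ and on $\{|x|\le3\eta\}$. It therefore changes neither the stable graph nor the part of the unstable graph over $\{|x|\le2\eta\}$. The rest of the unstable graph is obtained by flowing for a bounded time. So for small $W$ in any finite-dimensional space, it remains a Lagrangian graph in $\{H=h\}$, smooth in $(q,I,W)$, with $\dot x>0$ for $x\ge\eta$.

For small $W$, the maps $(q,I)\mapsto(q,\alpha_I^{u}(q))$ and $(q,I)\mapsto(q,\alpha_I^{s}(q))$ are embeddings, because $I=(H,p'')$ when $W=0$. Their images are hypersurfaces $\mathcal M^u$ and $\mathcal M^s$.

Regard $\alpha_I^u$ and $\alpha_I^s$ as closed one-forms. They have the same periods, namely those of $p\cdot dq$ on $\mathcal T_I$. Their pullbacks to $\Sigma$ therefore satisfy
$$(\alpha_I^u-\alpha_I^s)|_\Sigma=d\Delta_I$$
for a smooth mean-zero function $\Delta_I$ on $\Sigma$.

### Step 2. Choice of $W$

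**Claim.** *There is a small $W$, with $\|W\|_{C^m}\le1/(2m)$, such that the following holds in each channel. The function $\Delta_I$ has a nondegenerate critical point for every $I\in\mathcal J_m$ outside a compact set $N$. The projection of $N$ along each coordinate $a_i$ is Lebesgue-null in $\mathbb R^{d-2}$.*

Differentiate $\alpha_I^u$ at $W=0$ in a direction $W$. The derivative is a closed form that vanishes for $|x|<2\eta$. It thus equals $dS$, with $S=0$ there. Differentiating $|\alpha^u_I|^2/2+V_m=h$ gives $\alpha_I^u\cdot\nabla S=-W$. Up to a constant, the variation of $\Delta_I$ is therefore
$$S(z)=-\int_{-\infty}^0W(q(t;z))\,dt,\qquad z\in\Sigma,$$
where $q(t;z)$ is the flow of the vector field $\alpha_I^u$ for $W=0$.

By property 1, the map $(t,z)\mapsto q(t;z)$ is an injective local diffeomorphism for $t\le0$. By property 3, each of these trajectories meets the unique lift of $\mathcal O\times\mathbb T^{d-2}$ in $X^u$. Given $z_0\in\Sigma$, we may thus define $W$ in a small flow box by
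$$W(q(t;z))=-\rho(t)\varphi(z),\qquad\int\rho\,dt=1,$$
with $\varphi$ any smooth function supported close to $z_0$. Then $S|_\Sigma=\varphi$. So the variation of the derivatives of $\Delta_I$ at $z_0$ can be prescribed freely.

Consider the map
$$\mathcal G(W;I,z,\nu)=\big(\nabla\Delta_I(z),\ \nabla^2\Delta_I(z)\nu,\ \nabla^3\Delta_I(z)[\nu,\nu,\nu]\big)\in\mathbb R^{2d-1},$$
where $\nu$ is a unit vector in $\mathbb R^{d-1}$. We have shown that its $W$-derivative at $W=0$ is onto at every $(I,z,\nu)$. By compactness, one finite-dimensional space of perturbations gives surjectivity for all channels, all $(z,\nu)$, all $I$ near $\overline{\mathcal J_m}$ and all small $W$.

By parametric transversality, we can choose an arbitrarily small $W$ for which $0$ is a regular value of $\mathcal G(W;\cdot)$ in each channel. The variables $(I,z,\nu)$ range over a manifold of dimension $3d-4$. The zero set is therefore a manifold of dimension $d-3$, or empty.

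Let $N$ be the set of $I\in\overline{\mathcal J_m}$ that occur in this zero set. It is compact, and its projections to $\mathbb R^{d-2}$ are null.

At a degenerate maximum of $\Delta_I$, the third derivative vanishes along any null vector $\nu$ of the Hessian, so $\mathcal G=0$. Hence for $I\notin N$ every maximum of $\Delta_I$ is nondegenerate. This proves the claim and fixes $V_m$, with $\|V_m\|_{C^m}\le1/m$.

### Step 3. First integrals are constant on the graphs

Let $f\in\mathcal F_{V_m}$. Its traces $f^u(q,I)$ on $\mathcal M^u$ and $f^s(q,I)$ on $\mathcal M^s$ belong to $H^{1/2}_{\rm loc}$.

**Claim.** *Almost everywhere, $f^u=g^u(I)$ and $f^s=g^s(I)$ for some functions $g^u,g^s$.*

We treat $f^u$; the argument for $f^s$ is the same with time reversed.

The function $f$ is invariant under the Hamiltonian flow, and traces commute with diffeomorphisms. Hence, for almost every $I$, the function $u=f^u(\cdot,I)$ lies in $H^{1/2}_{\rm loc}(X^u)$ and satisfies $\alpha_I^u\cdot\nabla u=0$.

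Let $\tau_E$ be the period of $\Gamma_E$. By Fubini's theorem in the variables $(E,a)$, almost every $I$ also satisfies
$$\tau_E\,n\cdot a\notin2\pi\mathbb Z\qquad\text{for all }n\in\mathbb Z^{d-2}\setminus\{0\}. \tag{7}$$
Fix an $I$ with all these properties.

For $|x|<2\eta$ we have $\alpha_I^u=(Y(q'),a)$. The planar field $Y$ has the projection of $\Gamma_E$ as a hyperbolic repelling cycle. The Fourier coefficients $u_n(q')$ of $u$ in $q''$ satisfy
$$Y\cdot\nabla u_n+i(n\cdot a)u_n=0.$$

By Sternberg's theorem [S], a smooth local diffeomorphism of the line is smoothly linearisable at a hyperbolic fixed point. So there is a coordinate $r\in J=(-r_0,r_0)$ on a transversal to the cycle in which the backward return map is $r\mapsto\lambda r$, with $0<\lambda<1$. Let $\tau(r)$ be the return time, so that $\tau(0)=\tau_E$.

In flow coordinates, $u_n=e^{-i(n\cdot a)t}w(r)$, where $w\in H^{1/2}(J)$ and
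$$w(\lambda r)=e^{i(n\cdot a)\tau(r)}w(r). \tag{8}$$
Put $w_j(r)=w(\lambda^jr)$. The $H^{1/2}$ seminorm on the line is scale invariant, so
$$\iint_{J^2}\frac{|w_j(r)-w_j(r')|^2}{|r-r'|^2}\,dr\,dr'=\iint_{(\lambda^jJ)^2}\frac{|w(r)-w(r')|^2}{|r-r'|^2}\,dr\,dr'\longrightarrow0 .$$
By (8), $|w_j|=|w|$. A subsequence of $(w_j)$ therefore converges in $L^2(J)$ to a constant $w_\infty$.

If $n=0$, then $w_j=w$, so $w$ is constant.

If $n\ne0$, rescaling (8) and passing to the limit gives $w_\infty=e^{i(n\cdot a)\tau_E}w_\infty$. By (7), $w_\infty=0$. Since $|w_j|=|w|$, it follows that $w=0$.

Thus $u$ is constant near the projection of $\mathcal T_I$. Every backward trajectory in $X^u$ approaches that set, so $u$ is constant on $X^u$.

### Step 4. The constant depends only on the energy

Fix $I_0=(h_0,a_0)\in\mathcal J_m\setminus N$ and a nondegenerate critical point $z_0$ of $\Delta_{I_0}$. By the implicit function theorem, for $(h,a,b)$ near $(h_0,a_0,a_0)$ there is a point $z(h,a,b)\in\Sigma$ near $z_0$, depending smoothly on $(h,a,b)$, at which the tangential components of $\alpha^u_{(h,a)}$ and $\alpha^s_{(h,b)}$ agree.

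The normal components agree too, because both momenta have energy $h$ and $\dot x>0$. Flowing this common point for a short time $t$ gives points
$$P(\zeta)\in\mathcal M^u\cap\mathcal M^s,\qquad\zeta=(h,a,b,t)\in\mathbb R^{2d-2}.$$
The map $P$ is an immersion. Indeed, $(h,a)$ are smooth functions on $\mathcal M^u$, the parameter $b$ is a smooth function on $\mathcal M^s$, and the flow is transverse to $\{x=\pi\}$. Let $\mathcal H$ be its local image.

We check that $\mathcal M^u$ and $\mathcal M^s$ are transverse at the base point. Let $E^u$ and $E^s$ be the tangent spaces there to the two graphs with parameter $I_0$. Nondegeneracy of $z_0$ implies that $D_q(\alpha_{I_0}^u-\alpha_{I_0}^s)$ has rank at least $d-1$. Hence $\dim(E^u\cap E^s)\le1$, and so $E^u+E^s=\ker dH$. Since $dH$ does not vanish on $T\mathcal M^u$, transversality follows.

The functions $(h,a)$ define a submersion on $\mathcal H$, and their differentials vanish on $E^u$. Thus $\dim(E^u\cap T\mathcal H)\le d-1$, so $E^u\not\subset T\mathcal H$. Likewise $E^s\not\subset T\mathcal H$.

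Let $q(\zeta)$ be the position component of $P(\zeta)$. We can therefore choose $\nu_1,\nu_2\in\mathbb R^d$ so that the curves
$$c^u(\zeta,r)=\big(q(\zeta)+r\nu_1,\ \alpha^u_{(h,a)}(q(\zeta)+r\nu_1)\big),$$
$$c^s(\zeta,r)=\big(q(\zeta)+r\nu_2,\ \alpha^s_{(h,b)}(q(\zeta)+r\nu_2)\big)$$
are not tangent to $\mathcal H$ at the base point. By transversality,
$$\Psi(\zeta,r_1,r_2)=c^u(\zeta,r_1)+c^s(\zeta,r_2)-P(\zeta)$$
is a local diffeomorphism onto an open subset of phase space.

For almost every $\zeta$, the function $F=f\circ\Psi(\zeta,\cdot,\cdot)$ is in $H^1$ of a small disc. By Step 3, its traces on the two coordinate axes are the constants $g^u(h,a)$ and $g^s(h,b)$. Here slicing commutes with traces, as one sees by smooth approximation.

The Cauchy–Schwarz inequality on quarter circles gives
$$\int|\nabla F|^2\ge\frac2\pi\,|g^u(h,a)-g^s(h,b)|^2\int_0^{\rho_0}\frac{d\rho}\rho .$$
The last integral diverges. Hence $g^u(h,a)=g^s(h,b)$ for almost every $(h,a,b)$ near $(h_0,a_0,a_0)$.

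It follows that $\nabla_ag^s=0$ in distributions on $\mathcal J_m\setminus N$. By Step 2, the lines parallel to the $a_i$-axis that avoid $N$ form an open family of full measure. So $g^s$ is constant on almost every such line in the convex set $\mathcal J_m$, and $\partial_{a_i}g^s=0$ on all of $\mathcal J_m$. The sections of $\mathcal J_m$ at fixed $h$ are balls. We conclude:

> For every $f\in\mathcal F_{V_m}$ and every channel, the trace of $f$ on the part of $\mathcal M^s$ with $I\in\mathcal J_m$ is a function of $H$ alone.

### Step 5. The limit $m\to\infty$

Fix $e$, and let $f_m$ be the function $\phi_0^e$ for the potential $V_m$. By Lemma 5, these functions are bounded in $H^1(\mu_0)$, where $\mu_0$ is the Gibbs measure for $V=0$.

Let $f$ be the weak limit of a subsequence. It satisfies $p\cdot\nabla_qf=0$. Expanding in Fourier series in $q$ shows that $f=f(p)$. We prove that $f$ is radial.

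Fix $m_0\ge2$. For large $m$, use the coordinates $(q,h,a,\vartheta)\in\mathbb T^d\times\mathcal J_{m_0}\times\mathbb T$ given by
$$p'=\sqrt{2(h-V_m(q))-|a|^2}\,(\cos\vartheta,\sin\vartheta),\qquad p''=a .$$
Let $\tilde f_m$ be $f_m$ in these coordinates, and define $\tilde f(h,a,\vartheta)$ in the same way with $V=0$. The coordinate maps converge smoothly, so $\tilde f_m\rightharpoonup\tilde f$ in $H^1$.

Fix a channel $(k,\vartheta_0)$; it is a channel for all large $m$. Let $O_k=\{q:k\cdot q'\in(\pi,2\pi)\bmod2\pi\}$. Over $O_k\times\mathcal J_{m_0}$, the hypersurface $\mathcal M^s$ is a graph $\vartheta=\psi_m(q,h,a)$ with $|\psi_m-\vartheta_0|\le1/m$, by property 2.

By Step 4 and the Cauchy–Schwarz inequality in $\vartheta$, there are functions $g_m(h)$ with
$$\big\|\tilde f_m|_{\vartheta=\vartheta_0}-g_m\big\|_{L^2(O_k\times\mathcal J_{m_0})}\le m^{-1/2}\|\partial_\vartheta\tilde f_m\|_{L^2}\longrightarrow0 .$$
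The trace operator is weakly continuous, and functions of $h$ alone form a closed subspace of $L^2$. So $\tilde f|_{\vartheta=\vartheta_0}$ depends only on $h$.

The channel angles are dense in $\mathbb T$, and the trace depends continuously on $\vartheta$ in $L^2$. Since $m_0$ is arbitrary, $\tilde f=\tilde f(h,\vartheta)$ on the whole region $|a|^2<2h$. Therefore
$$\int|\nabla_pf|^2e^{-|p|^2/2}dp\ \ge\int_0^\infty\!\!\int_{\mathbb T}e^{-h}|\partial_\vartheta\tilde f|^2\left(\int_{|a|^2<2h}\frac{da}{2h-|a|^2}\right)d\vartheta\,dh .$$
The inner integral is infinite because $d-2\ge1$. Hence $\partial_\vartheta\tilde f=0$, and $f$ is radial.

Every weak limit point of $(f_m)$ is thus orthogonal to $e\cdot p$. By (4), $e\cdot K_0(V_m)e\to0$. This holds for every $e$, so $K_0(V_m)\to0$.

Finally, $\operatorname{tr}K_0$ is upper semicontinuous by Proposition 6. We can therefore replace $V_m$ by a trigonometric polynomial within $1/m$ of it in $C^m$, while increasing $\operatorname{tr}K_0$ by at most $1/m$. The resulting sequence is a bounded subset of $C^\infty$ on which no uniform bound $D_\gamma\ge c\gamma^{-1}\mathrm{Id}$ holds. ∎

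## 6. The joint limit: proof of Theorem 4

Recall that $X_s=(q_{s/\gamma},p_{s/\gamma})$ is stationary with generator $\mathcal L_\gamma$. If $u\in\mathcal P$ and $-\mathcal L_\gamma u=g$, Itô's formula gives
$$\int_0^tg(X_s)\,ds=u(X_0)-u(X_t)+\sqrt2\int_0^t\nabla_pu(X_s)\cdot d\tilde B_s, \tag{9}$$
where $\tilde B$ is a standard Brownian motion.

By Lemma 5, the right side has $L^2$ norm at most $C(1+\sqrt t)\|g\|_{H^1}$, uniformly in $\gamma\le1$. Time averaging is a contraction in $L^1$, and $\mathcal P$ is dense in $L^1(\mu)$. Hence, for every $g\in L^1(\mu)$,
$$\lim_{t\to\infty}\ \sup_{0<\gamma\le1}\mathbb E\left|\frac1t\int_0^tg(X_s)\,ds-\int g\,d\mu\right|=0. \tag{10}$$

Let $\Phi_\gamma=(\phi_\gamma^{e_1},\dots,\phi_\gamma^{e_d})$, where $(e_i)$ is the standard basis. By (9), the process in the theorem equals
$$\varepsilon\int_0^{t/\varepsilon^2}p(X_s)\,ds=M_t+R_0-R_t,\qquad R_t=\varepsilon\Phi_\gamma(X_{t/\varepsilon^2}). \tag{11}$$
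Here $M$ is a continuous martingale with brackets
$$\langle M^i,M^j\rangle_t=2\varepsilon^2\int_0^{t/\varepsilon^2}(\nabla_p\phi_\gamma^{e_i}\cdot\nabla_p\phi_\gamma^{e_j})(X_s)\,ds .$$

By Proposition 6, the function in this integral converges in $L^1(\mu)$ as $\gamma\to0$, and its limit has mean $(K_0)_{ij}$. Stationarity and (10) show that the brackets converge in $L^1$ to $2t(K_0)_{ij}$, whatever the relative rates of $\gamma$ and $\varepsilon$. By the martingale invariance principle [EK, Theorem 7.1.4], $M$ converges to a Brownian motion with covariance $2K_0$.

It remains to show that $\sup_{t\le t_1}|R_t|\to0$ in probability for each $t_1$. The functions $|\Phi_\gamma|^2$ are uniformly integrable as $\gamma\to0$, since $\Phi_\gamma$ converges in $L^2(\mu)$. For each $\delta>0$, therefore,
$$\mathbb P\Big(\max_{n\le t_1/\varepsilon^2}|R_{n\varepsilon^2}|>\delta\Big)\le\frac{t_1+\varepsilon^2}{\delta^2}\int_{|\Phi_\gamma|>\delta/\varepsilon}|\Phi_\gamma|^2\,d\mu\longrightarrow0 .$$

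By (11), the oscillation of $R$ on $[n\varepsilon^2,(n+1)\varepsilon^2]$ is at most that of $M$ plus $\varepsilon\int_n^{n+1}|p(X_s)|\,ds$. The maximum over $n\le t_1/\varepsilon^2$ of the first term tends to zero in probability, by tightness of $M$. The maximum of the second has fourth moment $O(\varepsilon^2)$, by stationarity. This completes the proof. ∎
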